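\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\qed}{\hfill\rule{6pt}{6pt}\par\medskip}
\newcommand{\pf}[1]{\par\medskip\noindent{\it #1.} }
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\tr}{tr}
\def\M{\mathfrak{M}}
\def\E{\mathbb{E}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\tc{\tilde{c}}
\def\om{\omega}
\def\la{\langle}
\def\ra{\rangle}

\title{The Space of Local Operators in the Ising Model\\ in a Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all solutions of the form factor equations of Zamolodchikov's
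$E_8$ scattering theory, which describes the critical Ising model in a magnetic
field. Every initial form factor is extended to all particle numbers by means of
Euler characteristics of tautological classes on quiver varieties. When the
solutions are filtered by their growth at large rapidities, they match the local
operators of the $c=1/2$ conformal field theory, family by family and level by
level.
\end{abstract}

\section{Introduction}
The critical Ising model in a magnetic field is described, in the scaling limit,
by Zamolodchikov's scattering theory of eight particles \cite{Z}. Its
ultraviolet limit is the conformal field theory (CFT) of central charge $1/2$.
The local operators of this CFT form three families, those of the identity, the
spin and the energy. One expects to recover these families from the $S$-matrix
alone, by solving the form factor equations \cite{CM,DS}. We prove this here for
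all left and right levels.

Label the particles by the nodes of the Dynkin diagram $E_8$, so that
$1,3,5,7,8,6,2$ form a chain and $4$ is joined to $8$. Let $A$ be the adjacency
matrix, $\theta=\pi i/30$ and $\tau=e^\theta$. The masses $m_1<\cdots<m_8$ form
an eigenvector of $A$ with eigenvalue $\tau+\tau^{-1}$. Put
\[
C(t)=t+t^{-1}-A,\qquad \tilde C(t)=C(t)^{-1}=\sum_{u\geq1}\tc(u)t^u,
\]
and $\tc(u)=0$ for $u\leq0$. One has $\tc_{ab}(u)=\tc_{ab}(30-u)\geq0$ for
$0\leq u\leq 30$. The $S$-matrix is \cite{Z,Do}
\begin{equation}
S_{ab}(\beta)=\prod_{u=1}^{29}\big(s_{u-1}(\beta)s_{u+1}(\beta)\big)^{\tc_{ab}(u)},
\qquad
s_u(\beta)=\frac{\sinh\frac12(\beta+u\theta)}{\sinh\frac12(\beta-u\theta)}.
\label{S}
\end{equation}
A simple pole $u\theta$, $0<u<30$, with $-i\res S_{ab}>0$ is a {\it bound state
pole}. It determines a particle $c$ and a decomposition $u=u_1+u_2$ into
positive integers by $m_a\tau^{u_1}+m_b\tau^{-u_2}=m_c$. The number
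$\Gamma_{abc}=(-i\res S_{ab})^{1/2}>0$ is symmetric in $a,b,c$.

Let $\alpha_a$ and $\om_a$ be the simple roots and the fundamental weights, with
$|\alpha_a|^2=2$, and put $\om_0=0$. Let $Q$ be the root lattice and
$P_+\subset Q$ the set of dominant weights, with the dominance order $<$. We
record a set of particles $a_1,\dots,a_n$ by its weight
$\lambda=\sum_j\om_{a_j}$. Watson's equations are solved in the usual way by
\[
F_\lambda=F_{a_1\cdots a_n}(\beta_1,\dots,\beta_n)
=J_\lambda(x_1,\dots,x_n)\prod_{j<k}\zeta_{a_ja_k}(\beta_j-\beta_k),
\qquad x_j=e^{\beta_j}.
\]
Here $\zeta_{ab}$ is the minimal two-particle form factor (Appendix A) and
$J_\lambda$ is a rational function, symmetric in the pairs $(a_j,x_j)$. On
$(\mathbb{C}^*)^n$ it may have poles only along $x_j=\tau^ux_k$, and only in the
following cases:
\begin{itemize}
\item a simple pole, if $u\theta$ is a bound state pole of $S_{a_ja_k}$;
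\item a simple pole, if $u=30$ and $a_j=a_k$;
\item a pole of any order, if $u\theta$ is a multiple pole of $S_{a_ja_k}$.
\end{itemize}
We call $F=(F_\lambda)_{\lambda\in P_+}$ a {\it solution} if in the first two
cases \cite{Sm,DM}
\begin{align}
-i\res_{\beta_1=\beta_2+u\theta}F_{aba_3\cdots a_n}
&=\Gamma_{abc}F_{ca_3\cdots a_n}(\beta_2+u_2\theta,\beta_3,\dots,\beta_n),
\label{bound}\\
-i\res_{\beta_1=\beta_2+\pi i}F_{aaa_3\cdots a_n}
&=\Big(1-\prod_{j\geq3}S_{aa_j}(\beta_2-\beta_j)\Big)
F_{a_3\cdots a_n}(\beta_3,\dots,\beta_n).
\label{kin}
\end{align}
No equation is imposed at the multiple poles. A solution has spin $s$ if every
$J_\lambda$ is homogeneous of degree $s$. For a space $U$ graded by spin we
write $\ch U=\sum_sq^s\dim U[s]$.

The levels of an operator are read from its asymptotics, as in \cite{DN}. Divide
the particles into two groups, possibly empty, with real rapidities $\beta'$ and
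$\beta''$. Let $\cO^{(k)}$ be the span of the solutions of definite spin such
that $F(\beta'-L,\beta'')=O(e^{kL})$ as $L\to+\infty$, for every $\lambda$ and
every division. On $\cO^{(k)}$ put
\[
\Delta_kF(\beta',\beta'')=\lim_{L\to+\infty}e^{-kL}F(\beta'-L,\beta'').
\]
The chiral subspace, the anti-chiral subspace and their intersection are
\[
\cB=\cO^{(0)},\qquad \bar\cB=\oplus_{k\geq0}\cO^{(k)}[-k],\qquad \cP=\cO^{(0)}[0].
\]
We write $\Delta$ for $\Delta_0$ on $\cB$ and for $\Delta_k$ on $\bar\cB[-k]$.
Let $\chi_0,\chi_1,\chi_2\in1+q\mathbb{Z}[[q]]$ be the normalized characters of
the irreducible Virasoro modules with central charge $1/2$ and highest weights
$0,1/16,1/2$.

\begin{theorem}\label{main}
$(1)$. Exactly three non-zero elements $\phi_0,\phi_1,\phi_2$ of $\cP$ have the
cluster property $\Delta\phi=\phi\otimes\phi$. They form a basis of $\cP$.

\noindent
$(2)$. We have $\cB=\oplus_i\cB_i$ and $\bar\cB=\oplus_i\bar\cB_i$, where
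$\cB_i$ is defined by $\Delta F=\phi_i\otimes F$ and $\bar\cB_i$ by
$\Delta F=F\otimes\phi_i$. With a suitable numbering,
\[
\ch\cB_i=\chi_i(q),\qquad \ch\bar\cB_i=\chi_i(q^{-1}).
\]

\noindent
$(3)$. For every $k\geq0$ the map $\Delta_k$ induces an isomorphism
\[
\cO^{(k)}/\cO^{(k-1)}\simeq\bigoplus_{i=0}^2\bar\cB_i[-k]\otimes\cB_i.
\]
In particular
$\sum_{l,k}\dim(\cO^{(k)}/\cO^{(k-1)})[l-k]\,q^l\bar q^k=\sum_i\chi_i(q)\chi_i(\bar q)$.
\end{theorem}

The strategy comes from Nakayashiki's work on the $SU(2)$ invariant Thirring
model \cite{N}. He sorts solutions by their first non-vanishing member, the
initial form factor. He then extends every initial form factor to all particle
numbers by inserting the functions $\prod_a(1-X_a^{-2}z^2)/\prod_j(1-x_jz)$ into
an integral over the $X_a$. These functions do not change when a residue is
taken, and at the initial particle number they produce the symmetric
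polynomials. We replace the integral by an Euler characteristic on a quiver
variety, and his functions by symmetric functions of the class $W-C(t)\cV$. For
the diagram $A_1$ and $t=i$ the generating function of the symmetric powers of
this class is his function, after renaming the variables. Two further things are
needed for $E_8$. We have to control the multiple poles, whose order goes up to
twelve, and we have to find out which initial form factors are compatible with
a growth condition.

Let us recall the earlier work. Operators were counted through form factors in
\cite{CM} for the thermal Ising model, and through initial form factors in
\cite{K} for several other models. The construction of \cite{N} was developed
further in \cite{JMMT}. The closest analogue of Theorem \ref{main} is the result
of Delfino and Niccoli \cite{DN} for the Lee-Yang model, which has one particle
and no multiple poles. For $E_8$, one- and two-particle form factors of the spin
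and the energy were computed in \cite{DM,DS}. The paper \cite{DS} arrives at
statement (1) by solving the lowest equations. Form factors of these two fields
with any number of lightest particles were proposed through a reduction of the
Bullough-Dodd model; see \cite{Al} and the references there. To our knowledge
the compatibility of all the equations had not been proved, and the descendants
had been neither constructed nor classified.

On the geometric side we use Nakajima's quiver varieties \cite{Na1,Na2} and the
relation between $\tilde C(t)$ and Dynkin quivers \cite{HL,Fu}. Our formula was
suggested by Lukyanov's form factors for affine Toda models \cite{Lu} and by
Nekrasov's $qq$-characters \cite{Ne}.

Section 2 shows that initial form factors have no poles. Section 3 constructs
the solutions, using properties of quiver varieties proved in section 4. The
chiral subspace is determined in section 5, and the proof of Theorem \ref{main}
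is finished in section 6. The appendices contain the facts on $\zeta_{ab}$ and
on $q$-series that we need.

\section{Space of initial form factors}
Put $\ell(\lambda)=(\lambda,\om_8)$. Its values on $\om_1,\dots,\om_8$ are
$6,10,12,15,18,20,24,30$. Fix a total order on $P_+$ which refines $<$ and along
which $\ell$ does not decrease. The {\it initial weight} of a solution $F\neq0$
is the first $\mu$ with $F_\mu\neq0$.

\begin{theorem}\label{initial}
If $\mu$ is the initial weight of a solution, then $J_\mu$ is a Laurent
polynomial.
\end{theorem}

This is a consequence of the following more precise statement.

\begin{prop}\label{pole}
Let $a_1=a$, $a_2=b$ and $\eta\in P_+$. Suppose that $J_{\om_a+\om_b+\eta}$ has
a pole along $x_1=\tau^ux_2$, $0<u\leq30$. Then there is a dominant weight
$\nu<\om_a+\om_b$ such that $F_{\nu+\eta}\neq0$, and such that
$m_c=|m_a\tau^u+m_b|$ in case $\nu$ is a fundamental weight $\om_c$.
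\end{prop}

For $u=30$ take $\nu=0$, by (\ref{kin}). Let $u<30$. By (\ref{S}) the pole of
$S_{ab}$ at $u\theta$ has order $\tc_{ab}(u-1)+\tc_{ab}(u+1)$, and just above it
on the imaginary axis $S_{ab}$ has the sign $(-1)^{\tc_{ab}(u+1)}$. So the bound
state poles are given by
\begin{equation}
\tc_{ab}(u-1)=1,\qquad \tc_{ab}(u+1)=0.
\label{bsp}
\end{equation}

Orient the diagram so that the nodes at even distance from $b$ are sinks. We
recall the Auslander-Reiten theory of this quiver (see \cite{HL,Fu}). The
indecomposable representations are labelled by the pairs $(d,p)$, where $d$ is a
node, $0\leq p\leq29$, and $p$ has the parity of the distance from $d$ to $b$.
The simple ones have $p=0,29$ and the injective ones have $p=28,29$. There are
exact sequences $0\to(d,p-1)\to\oplus_{d'\sim d}(d',p)\to(d,p+1)\to0$. For
$X=(d,p)$ and $Y=(d',p')$ the dimensions of Hom and Ext$^1$ are
\begin{equation}
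\hom(X,Y)=\tc_{dd'}(p'-p+1),\qquad \ext(X,Y)=\tc_{dd'}(p-p'-1).
\label{homext}
\end{equation}
The momentum $m_d\tau^p$ is additive on the above sequences. Hence it is a
linear function of the dimension vector.

For $M=\oplus_kM_k$ with $M_k=(d_k,p_k)$ put $\lambda(M)=\sum_k\om_{d_k}$. Give
the particle $d_k$ the rapidity $\beta+p_k\theta+z_k$, and add particles of
total weight $\eta$. Fix $\beta$ and the added rapidities generically. Define
germs at $z=0$ by
\[
e_M=\prod_{k\neq l}(z_k-z_l)^{\ext(M_k,M_l)},\qquad G_M=e_MJ_{\lambda(M)+\eta}.
\]
Let $M^{ss}$ be the semisimple representation with the dimension vector of $M$.
Denote by $G_{M^{ss}}|_M$ the result of giving the variable $z_k$ to every
composition factor of $M_k$.

\begin{lemma}\label{restrict}
The germ $G_M$ is holomorphic. It equals $G_{M^{ss}}|_M$ times an invertible
germ.
\end{lemma}

\pf{Proof}
The function $S_{dd'}$ has a pole at $29\theta$ only if $d\sim d'$, and then it
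is a bound state pole. So $G_{M^{ss}}$ is holomorphic.

Let $Z$ be a non-simple indecomposable summand of $M$. By Schofield's theorem
(see \cite{Ri}), applied to a Dynkin quiver, there is an exact sequence
$0\to Y\to Z\to X\to0$ with $X,Y$ indecomposable, $\ext(X,Y)=1$ and
$\hom(X,Y)=\hom(Y,X)=\ext(Y,X)=0$. By (\ref{bsp}) and (\ref{homext}) the pair
$X,Y$ sits at a bound state pole. By additivity of the momentum the bound state
is $Z$. Let $M'$ be obtained from $M$ by replacing $Z$ with $X\oplus Y$. By
descending induction on the number of summands we may assume the lemma for $M'$.

Equation (\ref{bound}) expresses $J_{\lambda(M)+\eta}$ as the residue of
$G_{M'}/e_{M'}$ at $z_X=z_Y$, multiplied by an invertible germ and by
$\prod_U\zeta_{XU}\zeta_{YU}/\zeta_{ZU}$. Here $U$ runs over the other summands
and $\zeta_{XU}$ is the factor $\zeta$ between $X$ and $U$. By (\ref{watson})
and (\ref{homext}), $\zeta_{XU}$ vanishes at $z_X=z_U$ to the order
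\[
\hom(X,U)+\ext(U,X)=\big(\hom(X,U)-\ext(X,U)\big)+\big(\ext(X,U)+\ext(U,X)\big).
\]
The first bracket is the Euler form, so it cancels in the ratio. The second
bracket turns $e_{M'}/(z_X-z_Y)$ into $\pm e_M$. Thus $G_M$ is
$G_{M'}|_{z_X=z_Y}$ times an invertible germ. \qed

\begin{lemma}\label{lower}
If $M$ is a degeneration of $M'$ and $M\not\simeq M'$, then
$\lambda(M')<\lambda(M)$.
\end{lemma}

\pf{Proof}
Put $h(d,p)=\hom(M,(d,p))-\hom(M',(d,p))$, and $h=0$ for $p<0$. Then $h\geq0$ by
semicontinuity, and $h=0$ on the injectives. By (\ref{homext}),
$h(d,p)+h(d,p-2)-\sum_{d'\sim d}h(d',p-1)$ is the difference of the
multiplicities of $(d,p)$ in $M$ and $M'$. So $h\neq0$, and summation over $p$
gives $\lambda(M)-\lambda(M')=\sum_{d,p}h(d,p)\alpha_d$. \qed

\pf{Proof of Proposition \ref{pole}}
Take $M=(a,u)\oplus(b,0)$. The parity of $u$ is correct because $S_{ab}$ has a
pole at $u\theta$. Suppose that $F_{\lambda(M')+\eta}=0$ for all $M'$ as in
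Lemma \ref{lower}. By that lemma and additivity of the momentum, it is enough to
show that $e_M$ divides $G_M$.

We use the restriction method of \cite{FR}. Let $R$ be the space of
representations with the dimension vector of $M$, and $H$ the group of base
changes. Each homogeneous component $g$ of $G_{M^{ss}}$ is symmetric in the
variables of each node, so it is a class in $H^*_H(R)$. The equivariant
cohomology of the orbit of $M'$ embeds into that of a point for a maximal torus
of ${\rm Aut}\,M'$. Under this embedding $g$ restricts to $g|_{M'}$. The normal
space of the orbit is ${\rm Ext}^1(M',M')$, with Euler class $\pm e_{M'}\neq0$.
So the Gysin sequences of the orbits break into short exact sequences.

Let $R^\circ$ be the union of the orbits whose closure contains $M$. It is open
in $R$, and the orbit of $M$ is closed in it. By Lemma \ref{restrict}, $g$
vanishes on every other orbit in $R^\circ$, hence on their union. Therefore
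$g|_{R^\circ}$ is a push-forward from the orbit of $M$, and $e_M$ divides
$g|_M$. Now apply Lemma \ref{restrict} to $M$. \qed

\section{Construction of form factors}
Let $\lambda=\sum_{j=1}^n\om_{a_j}$, $\mu\in Q$ and
$\lambda-\mu=\sum_av_a\alpha_a$. Take $V=\oplus_aV_a$ with $\dim V_a=v_a$, and
$W=\oplus_aW_a$ with one line in $W_{a_j}$ for each $j$. The quiver variety
$\M=\M(\lambda,\mu)$ parametrizes, up to $\prod_aGL(V_a)$, the triples
$(B,{\bf i},{\bf j})$ of the following kind \cite{Na1,Na2}. The map $B$ has a
component $B_h$ for each arrow $h$ of the doubled diagram, ${\bf i}:W\to V$ and
${\bf j}:V\to W$ are graded, $\sum_h\pm B_hB_{\bar h}+{\bf ij}=0$, and
${\bf i}(W)$ generates $V$ under $B$. The variety $\M$ is empty or smooth of
dimension $|\lambda|^2-|\mu|^2$. It is empty if some $v_a<0$.

The torus $T=\{(t,x_1,\dots,x_n)\}$ acts on $\M$. We identify $T$-modules with
their characters, so that $W_a=\sum_{a_j=a}x_j$. The tautological bundles
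$\cV_a$ are linearized so that $B:t\cV\to\cV$, ${\bf i}:tW\to\cV$ and
${\bf j}:t\cV\to W$ are equivariant. With $\la X,Y\ra=\sum_aX_a^*Y_a$, the class
of the cotangent bundle is
\begin{equation}
\cT(\cV,W)=t\big(\la\cV,W\ra+\la W,\cV\ra-\la\cV,C(t)\cV\ra\big).
\label{cot}
\end{equation}
We write $\chi(\M,\cdot)$ for the $T$-equivariant Euler characteristic. Put
\[
\cC=W-C(t)\cV,\qquad \cL^\xi=\otimes_a(\det\cC_a)^{(\om_a,\xi)},\qquad
x^\xi=\prod_jx_j^{(\om_{a_j},\xi)}\qquad(\xi\in Q).
\]
The class $\cC_a$ has rank $(\alpha_a,\mu)$. Let $f$ be a homogeneous polynomial
in variables $p_{a,r}$ of degree $r\in\mathbb{Z}\setminus\{0\}$. We obtain
$f(\cC)$ by substituting for $p_{a,r}$ the $r$-th power sum of the Chern roots
of $\cC_a$. We write $f_+$ or $f_-$ if only $r>0$ or only $r<0$ occur.

For $\kappa,\kappa'\in Q$ with $\kappa-\kappa'\in2Q$ set
$\mu=(\kappa-\kappa')/2$, $\xi=-(\kappa+\kappa')/2$ and
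\begin{equation}
K_\lambda=(-t)^{(|\lambda|^2-|\mu|^2)/2}\,
\chi\big(\M(\lambda,\mu),\cL^\xi\otimes f(\cC)\big).
\label{K}
\end{equation}
With $[z]=z+z^{-1}-t-t^{-1}=-t^{-1}(1-tz)(1-t/z)$ define
\[
\gamma_{ab}(u)=\frac1{t-t^{-1}}\prod_{l=1}^{u-2}[t^{u-l}]^{-\tc_{ab}(l)},\qquad
g_{ab}(u)=-i\zeta_{ab}(u\theta)\gamma_{ab}(u)\big|_{t=\tau},
\]
and $N_a=(-1)^{|\om_a|^2/2}|g_{aa}(30)|^{-1/2}$. Let $\Phi(\kappa,\kappa';f)$ be
the set of functions given by
\[
J_\lambda=N_{a_1}\cdots N_{a_n}K_\lambda\big|_{t=\tau}.
\]

\begin{theorem}\label{constr}
$(1)$. $\Phi(\kappa,\kappa';f)$ is a solution of spin
$(|\kappa'|^2-|\kappa|^2)/4+\deg f$.

\noindent
$(2)$. $K_\lambda=0$ unless $\lambda\geq\mu$. If $\mu\in P_+$, then
$K_\mu=x^\xi f(W)$.

\noindent
$(3)$. Put $y=e^{-L}$. As $L\to+\infty$,
\begin{multline*}
\Phi(\kappa,\kappa';f_-f_+)(\beta'-L,\beta'')\\
=\sum_{\rho\in\kappa+2Q}y^{(|\rho|^2-|\kappa|^2)/4+\deg f_-}
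\Big(\Phi(\kappa,\rho;f_-)(\beta')\,\Phi(\rho,\kappa';f_+)(\beta'')+o(1)\Big),
\end{multline*}
where only finitely many $\rho$ occur for a given set of particles.
\end{theorem}

Theorems \ref{initial} and \ref{constr} give a complete description of the
solutions.

\begin{cor}
Every non-zero symmetric Laurent polynomial $J_\mu$ is the initial term of a
solution. Every solution is a linear combination of the
$\Phi(\kappa,\kappa';f)$ which is finite in each weight.
\end{cor}

Part (2) of Theorem \ref{constr} holds because $\M(\mu,\mu)$ is a point. Part
(3) and the next two propositions are proved in section 4. In the propositions
$t$ is an indeterminate.

\begin{prop}\label{denom}
The Euler characteristic of any $T$-equivariant class on $\M$ is a Laurent
polynomial divided by
$\prod_{j,k=1}^n\prod_{u=2}^{30}(1-t^ux_k/x_j)^{\tc_{a_ja_k}(u-1)}$.
\end{prop}

\begin{prop}\label{residue}
Let $a_1=a$, $a_2=b$. Suppose that $u\theta$ is a bound state pole of $S_{ab}$
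with bound state $c$, or that $a=b$ and $u=30$. Put $x_1=t^ux_2$. Let $W'$, of
weight $\lambda'$, be obtained from $W$ by replacing the first two lines with
the line $t^{u_2}x_2$ at the node $c$ in the first case, and with nothing in the
second. Then $W-W'=C(t)V^0$ for a character $V^0$ with components in
$x_2\mathbb{Z}_{\geq0}[t]$, and
\begin{equation}
(1-t^ux_2/x_1)K_\lambda\big|_{x_1=t^ux_2}
=\gamma_{ab}(u)K_{\lambda'}(W')\prod_{j\geq3}\prod_{X\in V^0_{a_j}}[X/x_j]^{-1}.
\label{resK}
\end{equation}
Moreover $2\sum_{l<u}\tc_{ab}(l)=|\om_a+\om_b|^2-|\om_c|^2$, where $c=0$ in the
second case.
\end{prop}

\pf{Proof of Theorem \ref{constr} (1)}
Rescaling all $x_j$ shows that $K_\lambda$ has degree $(\mu,\xi)+\deg f$. This
gives the spin. By Proposition \ref{denom} we may put $t=\tau$, and the poles
with $u<30$ are of the permitted kind.

By (\ref{mesh}) and $W-W'=C(\tau)V^0$, the factors $\zeta$ between the first two
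particles and the $j$-th one equal $\prod_{X\in V^0_{a_j}}[X/x_j]$ times the
corresponding factor for $W'$. This cancels the product in (\ref{resK}). Thus
(\ref{bound}) holds with $\Gamma_{abc}$ replaced by
\[
\Gamma'{}^c_{ab}=N_aN_bN_c^{-1}g_{ab}(u).
\]
At $t=\tau$ we have $[\tau^k]<0$ for $1<k<30$, and $\zeta_{ab}(u\theta)$ has the
sign $(-1)^{(\om_a,\om_b)}$. By the last assertion of Proposition \ref{residue},
$g_{ab}(u)$ has the sign $(-1)^{(|\om_a|^2+|\om_b|^2-|\om_c|^2)/2}$. Hence
$\Gamma'{}^c_{ab}>0$ and $N_a^2g_{aa}(30)=1$.

For $u=30$ two poles collide at $t=\tau$. Let $r(x_2)$ be the right hand side of
(\ref{resK}), $s=t^{30}$ and $z=x_1/x_2$. The function
$G=(1-s/z)(1-sz)K_\lambda$ is regular near $t=\tau$, $z=-1$, and
\[
G|_{z=s}=(1-s^2)r(x_2),\qquad G|_{z=1/s}=(1-s^2)r(x_2/s).
\]
Letting $t\to\tau$ we get $G=0$ and $\partial_zG=r(x_2)-r(-x_2)$ at $z=-1$. So
$K_\lambda|_{t=\tau}$ has at most a simple pole at $\beta_1=\beta_2+\pi i$, with
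residue $r(x_2)-r(-x_2)$. We have seen that
\[
\prod_{X\in V^0_{a_j}}[X/x_j]
=\zeta_{aa_j}(\beta_2-\beta_j+\pi i)\,\zeta_{aa_j}(\beta_2-\beta_j).
\]
By (\ref{watson}) this gives
$r(-x_2)=r(x_2)\prod_jS_{aa_j}(\beta_2-\beta_j)$, and (\ref{kin}) follows.

It remains to prove $\Gamma'=\Gamma$. Take one of our sets $F$ with $F_b\neq0$.
Near $\beta_0=\beta_1+\pi i$, $\beta_1=\beta_2+u\theta$ the function
$F_{aab}(\beta_0,\beta_1,\beta_2)$ has only these two simple poles, because
$\tc_{ab}(29-u)=\tc_{ab}(u+1)=0$. Apply $-i\res$ at both. If we start with the
first pole, (\ref{kin}) gives $-\Gamma_{abc}^2F_b$. If we start with the second
and use $F_{ac}(\beta_0,\beta)=F_{ca}(\beta,\beta_0-2\pi i)$, we get
$-\Gamma'{}^c_{ab}\Gamma'{}^b_{ca}F_b$. Thus
$\Gamma'{}^c_{ab}\Gamma'{}^b_{ca}=\Gamma_{abc}^2$. This equation, its cyclic
permutations and positivity give $\Gamma'{}^c_{ab}=\Gamma_{abc}$. \qed

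\section{Some properties of quiver varieties}
For a class $X=\sum_kX_k-\sum_lY_l$ written in Chern roots put
$\Lambda(X)=\prod_k(1-X_k)/\prod_l(1-Y_l)$. Let $\Pi$ be the preprojective
algebra of $E_8$. The paths of length $k$ from $b$ to $a$ span a subspace of
$\Pi$ of dimension $\tc_{ab}(k+1)$ for $k\leq28$, and longer paths vanish
\cite{MOV}.

\pf{Proof of Proposition \ref{denom}}
Choose a basis of $\Pi$ consisting of paths $\gamma$. The matrix entries of the
maps ${\bf j}B_\gamma{\bf i}$ define an equivariant morphism $\psi:\M\to\E$ to a
vector space. The coordinates of $\E$ have the weights $t^ux_k/x_j$,
$2\leq u\leq30$, with multiplicity $\tc_{a_ja_k}(u-1)$. By the defining relation
and induction on the length, they determine ${\bf j}B_\gamma{\bf i}$ for all
paths.

The map $\psi$ factors through the projective morphism to the affine quotient
$\M_0$, whose points are the semisimple triples \cite{Na1}. A semisimple triple
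over $0\in\E$ has ${\bf i}={\bf j}=0$. It is then a semisimple $\Pi$-module, so
$B=0$. The coordinate rings are positively graded by $t$, hence $\M_0\to\E$ is
finite and $\psi$ is proper. Push the class forward to $\E$ and take a finite
free resolution. \qed

We turn to Proposition \ref{residue}. Let $T_0\subset T$ be the subtorus
$x_1=t^ux_2$. Write $W=W^0+Y$ and $W'=W^1+Y$, where $Y$ is the sum of the lines
with $j\geq3$. Call a triple {\it minimal} if $\ker{\bf j}$ contains no non-zero
$B$-invariant graded subspace. For a minimal triple the complex
\begin{equation}
t^2V_d\longrightarrow t\big(W_d\oplus\oplus_{d'\sim d}V_{d'}\big)\longrightarrow V_d
\label{complex}
\end{equation}
made of $B,{\bf i},{\bf j}$ is exact at both ends. Its middle cohomology has the
character $t\cC_d$.

\begin{lemma}\label{V0}
There is a minimal $T_0$-fixed triple on $(V^0,W^0)$, with non-zero image in
$\E$, such that $W^0-C(t)V^0=W^1$. Moreover
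\begin{equation}
\cT(V^0,W^0)=\sum_{l=1}^{u-1}\tc_{ab}(l)\big(t^{1+u-l}+t^{1-u+l}\big).
\label{T0}
\end{equation}
\end{lemma}

\pf{Proof}
Put $x_2=1$. Let ${\bf i}$ send the second line of $W^0$ to the generator of the
projective $\Pi$-module at $b$, and let it kill the first line. The paths of
length $u-2$ from $b$ to $a$ span a line in this module. Let ${\bf j}$ send it
onto the first line of $W^0$ and kill the other homogeneous components. Let
$V^0$ be the quotient by the largest submodule contained in $\ker{\bf j}$. Since
${\bf ij}=0$, we get a minimal triple with non-zero image in $\E$.

The lowest and highest terms of $V^0$ are $t$ at $b$ and $t^{u-1}$ at $a$. By
(\ref{complex}), $Z=W^0-C(t)V^0$ is therefore a sum of terms $t^p$ with $0<p<u$.
Its total momentum $\sum_dm_dZ_d(\tau)$ is $m_a\tau^u+m_b$. For $u=30$ this is
zero, so taking imaginary parts gives $Z=0$.

In both cases (\ref{cot}) gives
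\begin{equation}
\cT(V^0,W^0)=t\big(\la W^0,\tilde C(t)W^0\ra-\la Z,\tilde C(t)Z\ra\big).
\label{TZ}
\end{equation}
For $u<30$ regard $W^0$ and $Z$ as representations of the quiver of section 2,
a term $t^p$ at $d$ standing for $(d,p)$. They have the same dimension vector,
because $W^0-Z=C(t)V^0$. By (\ref{homext}) the constant term of (\ref{TZ}) is
$1-\ext(Z,Z)$. It is positive, since the $T$-orbit of our triple is a curve of
$T_0$-fixed points. So $\ext(Z,Z)=0$. The Euler form now gives
$\hom(Z,Z)=2-1=1$. Thus $Z$ has a single term, and its momentum shows $Z=W^1$.

Finally $t^{-1}\cT(V^0,W^0)$ is invariant under $t\to t^{-1}$ by (\ref{cot}). By
(\ref{TZ}) its terms of degree $\leq0$ are those of $t^{-u}\tilde C_{ab}(t)$,
and $\tc_{ab}(u)=0$ by parity. This proves (\ref{T0}). \qed

Let $p\in\E$ be the image of this triple, extended by zero on $Y$. Let
$\psi':\M'\to\E'$ be the morphism $\psi$ for $\M'=\M(\lambda',\mu)$ and $W'$.
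The next lemma is a form of Nakajima's description of the fibres
\cite[\S3.3]{Na2}. We include a proof because we need the equivariance.

\begin{lemma}\label{fibre}
There is a bijective $T_0$-equivariant morphism $\psi'^{-1}(0)\to\psi^{-1}(p)$
under which the class $\cV$ pulls back to $\cV'+V^0$.
\end{lemma}

\pf{Proof}
On $\psi'^{-1}(0)$ we have ${\bf j}=0$. So its points are the quotient modules
$V'$ of the projective module $\Pi\otimes tW'$ with the given dimension vector.

For a point of $\psi^{-1}(p)$ let $V'$ be the largest invariant graded subspace
of $\ker{\bf j}$. It is a $\Pi$-module. The quotient $V/V'$ is minimal and has
the same maps ${\bf j}B_\gamma{\bf i}$ as $V^0$, so it is uniquely isomorphic to
$V^0$. An extension of $V^0$ by a $\Pi$-module $V'$ is given by the components
$W\to V'$ of ${\bf i}$ and $V^0\to V'$ of $B$. They obey one linear relation at
each node and are taken modulo ${\rm Hom}(V^0,V')$. Thus the extension classes
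form the middle cohomology of ${\rm Hom}_\Pi(P,V')$, where $P$ is a complex of
projective modules
\[
\Pi\otimes t^2V^0\longrightarrow\Pi\otimes t(W\oplus AV^0)\longrightarrow\Pi\otimes V^0 .
\]
Modulo the radical of $\Pi$ this is (\ref{complex}) for $V^0$. Hence the first
map is split injective and the second is split surjective. So $P$ is
equivariantly homotopic to $\Pi\otimes tW'$, and extension classes correspond to
homomorphisms $\Pi\otimes tW'\to V'$. The extension is generated by ${\bf i}(W)$
exactly when it does not come from a proper submodule of $V'$, that is, when the
homomorphism is onto. Pushing out the universal extension along
$\Pi\otimes tW'\to\cV'$ gives the morphism. \qed

\pf{Proof of Proposition \ref{residue}}
Since $\tc_{ab}(u-1)=1$, the fixed locus $\E^{T_0}$ is the line through $p$. Its
coordinate has weight $t^ux_2/x_1$. Let $\mathcal{F}=\cL^\xi\otimes f(\cC)$, and
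let $N^*$ be the conormal bundle of $\M^{T_0}$. By the localization theorem
\cite{CG} we have
$\chi(\M,\mathcal{F})=\chi(\M^{T_0},\mathcal{F}/\Lambda(N^*))$. Push this class
forward to the line $\E^{T_0}$. It becomes a multiple of the structure sheaf,
and the restriction of the coefficient to $T_0$ is the fibre at $p$. The map
$\M^{T_0}\to\E^{T_0}$ is smooth over $\E^{T_0}\setminus0$, since $T$ acts
transitively there. By base change,
\[
(1-t^ux_2/x_1)\chi(\M,\mathcal{F})\big|_{T_0}
=\chi\big(\psi^{-1}(p)^{T_0},\mathcal{F}/\Lambda(N^*)\big).
\]
We have $\E'^{T_0}=0$. So Lemma \ref{fibre} gives a bijective morphism
$\M'^{T_0}\to\psi^{-1}(p)^{T_0}$ of smooth projective varieties, which is an
isomorphism. Under it $\cC=\cC'$, and by (\ref{cot})
\[
\cT(\cV,W)=\cT(\cV',W')+\cT(V^0,W^0)+t\big(\la V^0,Y\ra+\la Y,V^0\ra\big).
\]
The bundle $N^*$ is the part of this class on which $T_0$ acts non-trivially. By
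localization on $\M'$ the first term yields $\chi(\M',\mathcal{F})$. Take the
power of $-t$ in (\ref{K}) into account. Then the second term, with its single
trivial weight removed, yields $\gamma_{ab}(u)$ by (\ref{T0}), and the third
yields the product in (\ref{resK}). The last assertion of the proposition
follows from (\ref{T0}) at $t=1$. \qed

\pf{Proof of Theorem \ref{constr} (3)}
Now write $W=yW'+W''$, where $W'$ and $W''$ are the two groups of particles, of
weights $\nu$ and $\eta$. The fixed locus of the one-parameter group $y$ is the
union of the products $\M(\nu,\mu')\times\M(\eta,\mu'')$ with $\mu'+\mu''=\mu$
\cite{Na3}. There $\cC=y\cC'+\cC''$, and the conormal class is
$t(yZ+y^{-1}Z^*)$ with
\[
Z=\la W'',\cV'\ra+\la\cV'',W'\ra-\la\cV'',C(t)\cV'\ra .
\]
The class $Z$ has rank $d=(\nu,\eta)-(\mu',\mu'')$ and determinant
$(x')^\eta(x'')^{-\nu}\cL'^{-\mu''}\cL''^{\mu'}$. We have
\begin{align*}
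(-t)^d/\Lambda(tyZ+ty^{-1}Z^*)&=y^d\det Z\,(1+O(y)),\\
\cL^\xi f_-(\cC)f_+(\cC)&=y^{(\mu',\xi)+\deg f_-}\cL'^\xi\cL''^\xi
\big(f_-(\cC')f_+(\cC'')+O(y)\big).
\end{align*}
These expansions may be inserted into the localization formula, since $\M^T$ is
projective. By Proposition \ref{denom} the expansion in $y$ commutes with the
specialization $t=\tau$. By (\ref{asym}) the factors $\zeta$ between the groups
contribute $y^{-(\nu,\eta)}(x')^{-\eta}(x'')^\nu(1+o(1))$. Altogether we get
\[
y^{(\mu',\xi-\mu'')+\deg f_-}\,\cL'^{\xi-\mu''}f_-(\cC')\,\cL''^{\xi+\mu'}f_+(\cC'').
\]
With $\rho=\kappa-2\mu'$ this is the term in the theorem. \qed

We shall also need one explicit computation. For $i=0,1,2$ let $\Sigma_i$ be the
set of shortest vectors in $\om_i+2Q$. Then $\Sigma_0=\{0\}$,
$\Sigma_1=\{\pm\om_1\}$, and $\Sigma_2$ consists of sixteen vectors of square
length $4$, among them $\pm\om_2$ \cite{CS}.

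\begin{lemma}\label{trace}
For $i=0,1,2$ the value of
$-t\sum_{\rho\in\Sigma_i}\chi(\M(\om_1,0),\cL^{-\rho})$ at $t=\tau$ is
\[
0,\qquad 2\cos\frac\pi{30}=1.989\ldots,\qquad
18\cos\frac\pi{30}+\cot\frac\pi{30}=27.415\ldots .
\]
\end{lemma}

\pf{Proof}
The surface $\M(\om_1,0)$ is the minimal resolution of the Kleinian singularity
of type $E_8$ \cite{Kr}. Its symplectic form has weight $t^2$, and
\[
\chi(\cL^0)=\frac{1-t^{60}}{(1-t^{12})(1-t^{20})(1-t^{30})}
\]
vanishes at $t=\tau$. Let $D_a$ be the exceptional curves. The bundle $\cV_a$
has degree $\delta_{ab}$ on $D_b$ \cite{GV}, and (\ref{complex}) is exact away
from these curves. So $\cL^{\alpha_a}=\det\cC_a$ is the bundle of the divisor
$D_a$ with its natural linearization. The curve $D_8$ is fixed pointwise. Where
the curves at distances $r$ and $r+1$ from $D_8$ meet, their equations have the
weights $t^{2r+2}$ and $t^{-2r}$.

Put $h(\rho)=\chi(\cL^0)-\chi(\cL^{-\rho})$. We have to sum $t\,h(\rho)$ at
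$t=\tau$. The localization formula gives
$\chi(\cL^\rho)(t)=t^{-2}\chi(\cL^{-\rho})(t^{-1})$, so the terms for $\rho$ and
$-\rho$ are complex conjugate.

For dominant $\rho$ the bundle $\cL^{-\rho}$ is nef and has no higher
cohomology. So $h(\rho)$ is the character of a quotient of the coordinate ring,
of dimension $|\rho|^2/2$ by Riemann-Roch. This gives $h(\om_1)=1$. It also
gives $h(\om_2)=1+t^{12}$, since the function of degree $12$ vanishes on $D_8$
only to the order $6<(\om_8,\om_2)$.

The other elements of $\Sigma_2$ are $\pm\rho_1,\dots,\pm\rho_7$, where
$\rho_1=\alpha_4-\alpha_6$ and $\rho_{j+1}=\rho_j+2\alpha_a$ with
$a=6,8,7,5,3,1$ in turn. The normal bundle of $D_a$ is $t^{-2}$ times its
canonical bundle, and so has Euler characteristic $-t^{-2}$. Hence
$h(\rho_1)=1+t^{-2}$. The restriction of $\cL^{-\rho_j-\alpha_a}$ to $D_a$ is
trivial of weight $t^{2j-2}$. Adding $D_a$ twice, we get
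$h(\rho_{j+1})=h(\rho_j)+t^{2j-2}(1-t^{-2})$. Thus $h(\rho_j)=1+t^{2j-4}$, and
the sum for $i=2$ is $2\,{\rm Re}\sum_{j=1}^8(\tau+\tau^{2j-3})$. \qed

\section{Chiral subspace}
For $\mu=\sum_a\mu_a\om_a\in P_+$ put
$(q)_\mu=\prod_a\prod_{r=1}^{\mu_a}(1-q^r)$. It is shown in Appendix B that
\begin{equation}
X_i:=\sum_{\mu\in P_+}\frac{q^{(\mu,\mu-\om_i)}}{(q)_\mu}=\sum_{j=0}^i\chi_j,
\qquad i=0,1,2.
\label{fermionic}
\end{equation}
Let $U_i$ be the span of the solutions $\Phi(\rho,\kappa';f_+)$ with
$\rho\in\Sigma_i$. By Theorem \ref{constr} (3), $U_i\subset\cB$ and
\begin{equation}
\Delta\Phi(\rho,\kappa';f_+)
=\sum_{\rho'\in\Sigma_i}\Phi(\rho,\rho';1)\otimes\Phi(\rho',\kappa';f_+).
\label{coact}
\end{equation}
By Theorem \ref{constr} (2), the initial terms of the solutions
$\Phi(\om_i,\om_i-2\mu;f_+)$ span the space of symmetric polynomials times
$x^{\mu-\om_i}$. So $\ch U_i\geq X_i$ coefficientwise.

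\begin{theorem}\label{chiral}
Part $(1)$ of Theorem \ref{main} holds, and $\cB=\oplus_i\cB_i$. Moreover
$U_i=\oplus_{j\leq i}\cB_j$ and $\ch U_i=X_i$. In particular $\ch\cB_i=\chi_i$.
\end{theorem}

For the proof we need a lemma on limits and an upper bound for characters. We
keep the notation $y=e^{-L}$.

\begin{lemma}\label{limits}
Let $F$ be a solution.

\noindent
$(1)$. Fix the second group of particles. If $F(\beta'-L,\beta'')=O(y^s)$ for
every first group, then $\lim y^{-s}F(\beta'-L,\beta'')$ exists and is a
solution of spin $s$ in $\beta'$. If instead the first group is fixed and the
bound holds for every second group, the limit is a solution in $\beta''$.

\noindent
$(2)$. Suppose that $F(\beta^1-L_1-L_2,\beta^2-L_2,\beta^3)$ is $O(y_1^{s_1})$
for fixed $L_2$ and $O(y_2^{s_2})$ for fixed $L_1$. Then both iterated limits of
$y_1^{-s_1}y_2^{-s_2}F$ exist and they agree.
\end{lemma}

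\pf{Proof}
By (\ref{asym}) the factors $\zeta$ between different groups may be replaced by
exponentials in the limits. The denominator of $J_\lambda$ is a product of
monomials and binomials $x_j-\tau^ux_k$. So $J_\lambda(y_1y_2x^1,y_2x^2,x^3)$ is
a Laurent monomial in $y_1,y_2$ times a convergent power series, and residues
inside a group can be taken termwise. This gives (2). It also gives (1), because
$S_{ab}(\pm\infty)=1$. \qed

In particular, for $F\in\cO^{(k)}$ the function $\Delta_kF$ lies in
$\bar\cB[-k]$ with respect to $\beta'$ and in $\cB$ with respect to $\beta''$,
and
\begin{equation}
(\Delta\otimes1)\Delta_kF=(1\otimes\Delta)\Delta_kF.
\label{coass}
\end{equation}

We say that a graded subspace $U\subset\cB$ has the property $H_i(c)$ if, for
all $F\in U$ and $\eta\in P_+$, the assumption
\begin{equation}
F_{\nu+\eta}=0\quad\text{for all $\nu\in P_+$ with $\ell(\nu)<\ell(\om_c)$}
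\label{hyp}
\end{equation}
implies $F_{\om_c+\eta}(\beta-L,\beta'')=O(y^{(\om_c,\om_c-\om_i)})$. Here
$\beta$ is the rapidity of the particle $c$.

\begin{prop}\label{upper}
We have $\ch U\leq X_i$ in each of the following cases:
$i=0$ and $U$ has $H_0(1)$;
$i=1$ and $U$ has $H_1(1)$, $H_1(2)$, $H_1(3)$;
$i=2$ and $U$ has $H_2(1)$, $H_2(2)$.
\end{prop}

\pf{Proof}
It is enough to prove $H_i(c)$ for all $c$. Indeed, let $\mu=\om_c+\eta$ be the
initial weight of $F\in U$. Then (\ref{hyp}) holds. By $H_i(c)$ and
(\ref{asym}), $J_\mu$ has order at least $(\om_c,\mu-\om_i)$ in the variable of
the particle $c$. By Theorem \ref{initial}, $J_\mu$ is therefore
$x^{\mu-\om_i}$ times a symmetric polynomial.

We use the following bound state poles of $S_{1b}$:
\[
\begin{array}{c|cccccc}
b&1&3&5&7&2&4\\ \hline
c&3&5&7&8&4&6\\
(u_1,u_2)&(1,1)&(2,1)&(3,1)&(4,1)&(5,3)&(5,2)
\end{array}
\]
In each column $\alpha=\om_1+\om_b-\om_c$ is the sum of the simple roots on the
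path from $1$ to $b$, and $|\om_c|^2=|\om_1+\om_b|^2-2$. For $\nu\in P_+$ we
have:

(a) if $\nu<\om_1+\om_b$ and $\nu\neq\om_c$, then $\ell(\nu)<\ell(\om_c)$;

(b) if $\ell(\nu)<\ell(\om_b)$, then $\ell(\nu+\om_1)<\ell(\om_c)$; also
$\ell(\om_b)<\ell(\om_c)$.

\noindent
In the first four columns $\ell(\alpha)=0$, so (b) is clear. A counterexample to
(a) would differ from $\om_1+\om_b$ by simple roots other than $\alpha_8$. These
span a system of type $A_4\times A_2\times A_1$, for which $\om_c$ is the only
dominant weight below $\om_1+\om_b$. For the last two columns note that the
values $\leq21$ of $\ell$ on $P_+$ are $0,6,10,12,15,16,18,20,21$. The values
$15,16,21$ are taken only by $\om_4$, $\om_1+\om_2$, $\om_1+\om_4$, and the
value $20$ only by $\om_6$ and $2\om_2$. The weight $2\om_2$ is not below
$\om_1+\om_4$, as they have the same length.

Assume $H_i(1)$, $H_i(b)$ and (\ref{hyp}). Fix generic $\beta''$ and put
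$z=x_1/x_2$ and
\[
G(x_1,x_2)=(z+z^{-1}-\tau^u-\tau^{-u})\,
x_1^{-(\om_1,\eta)}x_2^{-(\om_b,\eta)}J_{\om_1+\om_b+\eta}.
\]
By (a) and Proposition \ref{pole}, $G$ is holomorphic for small non-zero
$x_1,x_2$. By (b) we can apply $H_i(1)$ to $\om_b+\eta$ and $H_i(b)$ to
$\om_1+\eta$. Hence $G$ is $x_1^{n_1}x_2^{n_2}$ times a power series, where
\begin{gather*}
n_1=(\om_1,\om_1+\om_b-\om_i)-1,\qquad n_2=(\om_b,\om_1+\om_b-\om_i)-1,\\
n_1+n_2=(\om_c,\om_c-\om_i)-(\alpha,\om_i).
\end{gather*}
Apply (\ref{bound}) to both orderings of the two particles. As $x=e^\beta\to0$
we get
\[
G(\tau^{\pm u_1}x,\tau^{\mp u_2}x)=(c_0+o(1))F_{\om_c+\eta}(\beta,\beta''),
\]
with the same $c_0\neq0$ for both signs. If $(\alpha,\om_i)=0$, this proves
$H_i(c)$.

Otherwise $(\alpha,\om_i)=1$. Compare the two signs. The coefficient of
$x_1^{n_1}x_2^{n_2}$ in $G$ must vanish unless $u_1n_1-u_2n_2\in30\mathbb{Z}$,
and its vanishing gives $H_i(c)$ again. For $i=2$ this case occurs only for
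$b=2$, where $u_1n_1-u_2n_2=2$. For $i=1$ and $b=3,5,7,2,4$ the values are
$-1,-2,-3,-4,-4$. The column $b=1$ is not needed for $i=1$, since $H_1(3)$ is
assumed.

It remains to deduce $H_0(2)$ from $H_0(1)$. For $c=2$ the assumption
(\ref{hyp}) says $F_\eta=F_{\om_1+\eta}=0$. So $J_{2\om_1+\eta}$ has poles in
$z$ only at $\tau^{\pm2}$ and $\tau^{\pm12}$, and they are simple. Define $G$ as
above with the two factors for $u=2,12$. By $H_0(1)$ it is $x_1^2x_2^2$ times a
power series. The residue at $u=12$ gives $F_{\om_2+\eta}=O(x^4)$. \qed

\pf{Proof of Theorem \ref{chiral}}
The exponents in $H_2(1)$ and $H_2(2)$ are zero, so $\cB$ has these properties.
Hence
\[
\cB=U_2,\qquad \ch\cB=X_2=3+2q+3q^2+\cdots.
\]
By (\ref{coass}), $\cP$ is a three dimensional coalgebra and $\cB$ is a comodule
over it. For $F\in\cP$ let $e_0(F)$ be its zero-particle value and
$e_a(F)=F_a/N_a$. The initial weights in spin zero are $0,\om_1,\om_2$. So
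$e_0,e_1,e_2$ form a basis of the algebra $\cP^*$, and $e_0$ is the unit.

We compute the product from the two-particle form factors, as in \cite{DS}. Let
$b=1,2$ and $F\in\cP$. Since $(\om_1,\om_b)=2$, the function $J_{\om_1+\om_b}$
of $z=x_1/x_2$ vanishes to the second order at $0$ and $\infty$. By
(\ref{bound}) and (\ref{kin}),
\[
\frac{J_{\om_1+\om_b}}{N_1N_b}=\sum_u\frac{r_u\,e_c(F)}{z+z^{-1}-\tau^u-\tau^{-u}},
\qquad r_u=(\tau^u-\tau^{-u})\gamma_{1b}(u)\big|_{t=\tau}.
\]
The sum is over $(u,c)=(2,3),(12,2),(20,1)$ for $b=1$, and over
$(u,c)=(8,4),(14,3),(18,2),(24,1)$ for $b=2$. Expansion at $z=0$ gives
\[
\sum_ur_ue_c=0,\qquad e_1e_b=\sum_u(\tau^u+\tau^{-u})r_ue_c .
\]
We have $\tilde C_{11}=t+t^{11}+t^{19}+t^{29}+\cdots$ and
$\tilde C_{12}=t^7+t^{13}+t^{17}+t^{23}+\cdots$. To four decimals the numbers
$r_u$ are $1.9890$, $-7.7397$, $3.6342$ for $b=1$, and $7.1095$, $-18.9245$,
$30.1163$, $-3.9563$ for $b=2$. Eliminating $e_3$ and $e_4$ we find, to three
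decimals,
\[
e_1^2=-10.744\,e_1+10.358\,e_2,\qquad e_1e_2=-27.348\,e_1+24.236\,e_2 .
\]
So multiplication by $e_1$ has three distinct eigenvalues, namely $0$ and,
approximately, $1.99$ and $11.50$. Therefore $\cP^*\simeq\mathbb{C}^3$. Let
$\phi_0,\phi_1,\phi_2\in\cP$ be its characters in this order; $\phi_0$ is the
identity operator. This proves part (1) of Theorem \ref{main} and
$\cB=\oplus_i\cB_i$.

Consider the matrix $M^{(i)}=(\Phi(\rho,\rho';1))_{\rho,\rho'\in\Sigma_i}$ with
entries in $\cP$. We have $e_0(M^{(i)})=1$. By (\ref{coact}),
$M^{(i)}=\sum_j\phi_jR^{(i)}_j$ with complementary idempotent matrices
$R^{(i)}_j$. Lemma \ref{trace} gives the number
$\tr e_1(M^{(i)})=\sum_je_1(\phi_j)\,{\rm rank}\,R^{(i)}_j$. The ranks are
non-negative integers, and the only possible values are
\begin{equation}
({\rm rank}\,R^{(i)}_j)_{j=0,1,2}=(1,0,0),\quad(1,1,0),\quad(7,8,1)
\qquad\text{for $i=0,1,2$}.
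\label{ranks}
\end{equation}
By (\ref{coact}) we conclude that
$U_i\subset\cB_{\leq i}:=\oplus_{j\leq i}\cB_j$.

It remains to show $\ch\cB_{\leq i}\leq X_i$ for $i=0,1$. Multiplication by
$\sum_jm_{a_j}x_j$ preserves each $\cB_i$. Applying it to $\phi_1$ and $\phi_2$
shows that $\cB_1$ and $\cB_2$ are non-zero in every spin $s\geq0$. Now
$X_0=1+q^2+\cdots$ and $X_1=2+q+2q^2+\cdots$. Comparison with $\ch\cB$ shows
that $\ch\cB_{\leq i}$ agrees with $X_i$ up to $q^2$. So the initial weights in
these spins can be read from the sum $X_i$. In $\cB_0$ the only initial weight
in spin $\leq1$ is $0$. In $\cB_{\leq1}$ the initial weights are $0,\om_1$ in
spin $\leq1$ and $\om_1,\om_2$ in spin $2$.

The property $H_1(1)$ is trivial. Suppose that $H_0(1)$, $H_1(2)$ or $H_1(3)$
fails for $F\in\cB_{\leq i}$ and $\eta$. The exponents in these properties are
$2,2,3$. Let $s$ be the least order in $y$ of $F(\beta'-L,\beta'')$, taken over
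all first groups, with a second group of weight $\eta$. Then $s$ is smaller than
the exponent. By Lemma \ref{limits}, for suitable $\beta''$ the limit of
$y^{-s}F(\beta'-L,\beta'')$ is a non-zero element of $\cB_{\leq i}$ of spin $s$.
By (\ref{hyp}) it vanishes at all weights $\nu$ with $\ell(\nu)<\ell(\om_c)$.
This contradicts the list of initial weights. So Proposition \ref{upper} applies
to $\cB_{\leq i}$. \qed

\section{Anti-chiral subspace and the total space}
The substitution $J_\lambda(x)\mapsto J_\lambda(x^{-1})$ replaces
$F_{a_1\cdots a_n}(\beta_1,\dots,\beta_n)$ with
$F_{a_n\cdots a_1}(-\beta_n,\dots,-\beta_1)$. It preserves (\ref{bound}) and
(\ref{kin}), maps $\cB$ onto $\bar\cB$ and exchanges the two factors of
$\Delta$. It preserves $e_0,e_1,e_2$, so it fixes $\cP$ pointwise. Thus Theorem
\ref{chiral} gives $\bar\cB=\oplus_i\bar\cB_i$ and
$\ch\bar\cB_i=\chi_i(q^{-1})$. This completes part (2) of Theorem \ref{main}.

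\begin{cor}\label{anti}
The solutions $\Phi(\kappa,\rho;f_-)$ with $\rho\in\Sigma_i$ span
$\oplus_{j\leq i}\bar\cB_j$.
\end{cor}

\pf{Proof}
They lie in this space by Theorem \ref{constr} (3) and (\ref{ranks}). The
solutions $\Phi(2\mu-\om_i,-\om_i;f_-)$ have the initial terms
$x^{\om_i-\mu}f_-(W)$, up to constants. So the span has character at least
$X_i(q^{-1})$. \qed

\pf{Proof of Theorem \ref{main} (3)}
The kernel of $\Delta_k$ is $\cO^{(k-1)}$, because orders in $y$ are integers.
By (\ref{coass}) the image lies in $\oplus_i\bar\cB_i[-k]\otimes\cB_i$. We show
by induction on $i$ that it contains the $i$-th summand.

For $\kappa,\kappa'\in\om_i+2Q$ consider the row and the column
\[
\bar\Psi=(\Phi(\kappa,\rho;f_-))_{\rho\in\Sigma_i},\qquad
\Psi=(\Phi(\rho,\kappa';f_+))_{\rho\in\Sigma_i},
\]
where $\bar\Psi$ has spin $-k$. Write $R_j=R^{(i)}_j$. By Theorem \ref{constr}
(3), the components of $\bar\Psi$ in $\bar\cB_j$ and of $\Psi$ in $\cB_j$ are
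$\bar\Psi R_j$ and $R_j\Psi$. The same theorem shows that
$\Phi(\kappa,\kappa';f_-f_+)\in\cO^{(k)}$ and
\[
\Delta_k\Phi(\kappa,\kappa';f_-f_+)=\bar\Psi\otimes\Psi
=\sum_{j\leq i}\bar\Psi R_j\otimes R_j\Psi .
\]
The terms with $j<i$ lie in the image by induction. By (\ref{ranks}), $R_i$ has
rank one. Write $R_i=vw$ with a column $v$ and a row $w$, so that $wv=1$. The
last term is then the pure tensor $(\bar\Psi v)\otimes(w\Psi)$. By Theorem
\ref{chiral} the elements $w\Psi$ span $\cB_i$ as $\kappa'$ and $f_+$ vary. By
Corollary \ref{anti} the elements $\bar\Psi v$ span $\bar\cB_i[-k]$ as $\kappa$
and $f_-$ vary. The two choices are independent, so the image contains
$\bar\cB_i[-k]\otimes\cB_i$. \qed

\section{Concluding remarks}
The proof gives closed formulae for all form factors of the primary fields. By
(\ref{ranks}),
\[
\phi_1=\tr M^{(1)}-\phi_0,\qquad \phi_2=\tr M^{(2)}-8\phi_1-7\phi_0 .
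\]
Lemma \ref{trace} then gives $e_1(\phi_1)=2\cos\frac\pi{30}$ and
$e_1(\phi_2)=2\cos\frac\pi{30}+\cot\frac\pi{30}$. The entry
$\Phi(\om_1,-\om_1;1)$ of $M^{(1)}$ has $e_0=0$ and $e_1=1$, so
\[
\phi_1=\phi_0+2\cos\frac\pi{30}\;\Phi(\om_1,-\om_1;1).
\]
Thus the form factors of $\phi_1$ are, up to explicit factors, the Euler
characteristics of the structure sheaves of the varieties $\M(\lambda,\om_1)$ at
$t=e^{\pi i/30}$.

These formulae can be compared with the tables of \cite{DS}, where the two
cluster solutions are identified with the spin and the energy. We find
\[
\frac{e_1(\phi_2)}{e_1(\phi_1)}=1+\frac1{2\sin(\pi/30)}=5.783386\ldots,
\]
and the ratio of the tabulated one-particle form factors is
$3.70658437/0.64090211=5.783386\ldots$. The signs $(-1)^{|\om_a|^2/2}$ of the
constants $N_a$ also agree with the signs of the eight tabulated values for each
field.

In \cite{N} the chiral subspace is defined as the image of the lifting map. Here
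the subspaces and the three families are defined by asymptotic conditions, so
they do not depend on a choice of lifts. Theorem \ref{main} is a statement on
the solutions of the bootstrap equations. We have not constructed a Virasoro
action on them, and we have not considered the correlation functions built from
them.

\appendix
\section{Functions $\zeta_{ab}(\beta)$}
The minimal form factors of \cite{DM} can be written, for
$0<{\rm Im}\,\beta<2\pi$, as
\[
\zeta_{ab}(\beta)={\rm const}\cdot\exp\Big(2\int_0^\infty\frac{dk}k\,
\frac{2\cosh(k/30)\,\tilde C_{ab}(e^{-k/30})}{\sinh k}\,
\sin^2\frac{k(\pi i-\beta)}{2\pi}\Big).
\]
They are meromorphic, symmetric in $a,b$, and satisfy
\begin{equation}
\zeta_{ab}(\beta)=S_{ab}(\beta)\zeta_{ab}(-\beta)=\zeta_{ab}(2\pi i-\beta).
\label{watson}
\end{equation}
In $0\leq{\rm Im}\,\beta\leq2\pi$ they have no zeros or poles, except for simple
zeros at $0$ and $2\pi i$ when $a=b$.

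Since $\tilde C_{ab}(1)=(\om_a,\om_b)$, the exponential behaves as a positive
constant times $e^{\pm(\om_a,\om_b)(\beta-\pi i)}$ for
${\rm Re}\,\beta\to\pm\infty$. We choose the constant in $\zeta_{ab}$ so that
\begin{equation}
\zeta_{ab}(\beta)\,e^{\mp(\om_a,\om_b)\beta}\to1\qquad({\rm Re}\,\beta\to\pm\infty).
\label{asym}
\end{equation}
By (\ref{watson}) and $S_{ab}(\pm\infty)=1$ this holds on every horizontal line.
With this choice $\zeta_{ab}$ has the sign $(-1)^{(\om_a,\om_b)}$ between $0$
and $2\pi i$. Finally,
\begin{equation}
\frac{\zeta_{ab}(\beta+\theta)\zeta_{ab}(\beta-\theta)}
{\prod_{d\sim a}\zeta_{db}(\beta)}
=(e^\beta+e^{-\beta}-\tau-\tau^{-1})^{\delta_{ab}}.
\label{mesh}
\end{equation}
Indeed, on the left hand side the $\beta$-dependent part of the integrand is
multiplied by the matrix $C(e^{-k/30})$, which cancels $\tilde C$. We also have
\[
\exp\Big(2\int_0^\infty\frac{dk}{k\sinh k}\sin^2\frac{k(\pi i-\beta)}{2\pi}\Big)
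=-i\sinh\frac\beta2 .
\]
So the left hand side is a constant times
$(\sinh\frac{\beta+\theta}2\sinh\frac{\beta-\theta}2)^{\delta_{ab}}$. The
constant is fixed by (\ref{asym}).

\section{Character identities}
The identities (\ref{fermionic}) were conjectured in \cite{KKMM}, and the case
$i=0$ was proved in \cite{WP}. We derive all three by the method of Cherednik
and Feigin \cite{CF}.

For a Weyl invariant series $g$ let $\la g\ra$ be the constant term of
$g\,(q;q)_\infty^8\prod_\alpha(e^\alpha;q)_\infty$ divided by the order of the
Weyl group. The product is over all roots. Let
$\Theta=(q;q)_\infty^{-8}\sum_{\xi\in Q}q^{|\xi|^2/2}e^\xi$ be the character of
the level one module of $E_8^{(1)}$. The $q$-Hermite polynomials $P_\lambda$,
that is, the Macdonald polynomials with second parameter zero, satisfy \cite{CF}
\[
\la P_\lambda P_\mu\ra=\delta_{\lambda\mu}(q)_\mu,\qquad
\la P_\lambda P_\mu\Theta\ra=q^{|\lambda-\mu|^2/2}.
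\]
Expand $\Theta$ and $\Theta P_{\om_i}$ in the $P_\mu$ and use $|\om_i|^2=2i$.
This gives $\la\Theta^2P_{\om_i}\ra=q^iX_i$.

For $j=0,1,2$ let $\vartheta_j$ be the character of the irreducible $E_8$-module
with highest weight $\om_j$. Let $\Theta_j=\vartheta_j+O(q)$ be the character of
the corresponding level two module. The coset decomposition \cite{KW} reads
$\Theta^2=\sum_jq^j\chi_j\Theta_j$. The Weyl-Kac formula at the levels $0,1,2$
gives
\[
\la\vartheta_1\ra=-q,\qquad\la\vartheta_2\ra=0,\qquad
\la\vartheta_j\Theta\ra=\delta_{j0},\qquad\la\vartheta_j\Theta_k\ra=\delta_{jk}.
\]
The only dominant weights below $\om_2$ are $0$ and $\om_1$. So the relations
$\la P_{\om_i}\ra=\delta_{i0}$ and $\la P_{\om_i}\Theta\ra=q^i$ force
$P_{\om_i}=\sum_{j\leq i}q^{i-j}\vartheta_j$. Therefore
$\la\Theta^2P_{\om_i}\ra=q^i\sum_{j\leq i}\chi_j$, which proves
(\ref{fermionic}).

\begin{thebibliography}{99}
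\bibitem{Al} O. Alekseev, Form factors in the Bullough-Dodd related models: the
Ising model in a magnetic field, arXiv:1106.4758.
\bibitem{CM} J. Cardy and G. Mussardo, Form factors of descendent operators in
perturbed conformal field theories, Nucl. Phys. B340 (1990) 387.
\bibitem{CF} I. Cherednik and B. Feigin, Rogers-Ramanujan type identities and
Nil-DAHA, Adv. Math. 248 (2013) 1050, arXiv:1209.1978.
\bibitem{CG} N. Chriss and V. Ginzburg, Representation Theory and Complex
Geometry, Birkh\"auser, 1997.
\bibitem{CS} J. Conway and N. Sloane, Sphere Packings, Lattices and Groups,
Springer, 1988.
\bibitem{DM} G. Delfino and G. Mussardo, The spin-spin correlation function in
the two-dimensional Ising model in a magnetic field at $T=T_c$, Nucl. Phys. B455
(1995) 724.
\bibitem{DN} G. Delfino and G. Niccoli, Isomorphism of critical and off-critical
operator spaces in two-dimensional quantum field theory, Nucl. Phys. B799 (2008)
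364, arXiv:0712.2165.
\bibitem{DS} G. Delfino and P. Simonetti, Correlation functions in the
two-dimensional Ising model in a magnetic field at $T=T_c$, Phys. Lett. B383
(1996) 450, hep-th/9605065.
\bibitem{Do} P. Dorey, Root systems and purely elastic S-matrices, Nucl. Phys.
B358 (1991) 654.
\bibitem{FR} L. Feh\'er and R. Rim\'anyi, Classes of degeneracy loci for
quivers: the Thom polynomial point of view, Duke Math. J. 114 (2002) 193.
\bibitem{Fu} R. Fujita, Graded quiver varieties and singularities of normalized
R-matrices for fundamental modules, Selecta Math. 28 (2022), arXiv:1911.12693.
\bibitem{GV} G. Gonzalez-Sprinberg and J.-L. Verdier, Construction
g\'eom\'etrique de la correspondance de McKay, Ann. Sci. \'Ecole Norm. Sup. 16
(1983) 409.
\bibitem{HL} D. Hernandez and B. Leclerc, Quantum Grothendieck rings and derived
Hall algebras, J. Reine Angew. Math. 701 (2015) 77.
\bibitem{JMMT} M. Jimbo, T. Miwa, E. Mukhin and Y. Takeyama, Form factors and
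action of $U_{\sqrt{-1}}(\widetilde{sl}_2)$ on $\infty$-cycles, Commun. Math.
Phys. 245 (2004) 551.
\bibitem{KW} V. Kac and M. Wakimoto, Modular and conformal invariance
constraints in representation theory of affine algebras, Adv. Math. 70 (1988)
156.
\bibitem{KKMM} R. Kedem, T. Klassen, B. McCoy and E. Melzer, Fermionic
quasi-particle representations for characters of
$(G^{(1)})_1\times(G^{(1)})_1/(G^{(1)})_2$, Phys. Lett. B304 (1993) 263,
hep-th/9211102.
\bibitem{K} A. Koubek, The space of local operators in perturbed conformal field
theories, Nucl. Phys. B435 (1995) 703, hep-th/9501029.
\bibitem{Kr} P. Kronheimer, The construction of ALE spaces as hyper-K\"ahler
quotients, J. Differential Geom. 29 (1989) 665.
\bibitem{Lu} S. Lukyanov, Form-factors of exponential fields in the affine
$A^{(1)}_{N-1}$ Toda model, Phys. Lett. B408 (1997) 192.
\bibitem{MOV} A. Malkin, V. Ostrik and M. Vybornov, Quiver varieties and
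Lusztig's algebra, Adv. Math. 203 (2006) 514.
\bibitem{Na1} H. Nakajima, Quiver varieties and Kac-Moody algebras, Duke Math.
J. 91 (1998) 515.
\bibitem{Na2} H. Nakajima, Quiver varieties and finite dimensional
representations of quantum affine algebras, J. Amer. Math. Soc. 14 (2001) 145.
\bibitem{Na3} H. Nakajima, Quiver varieties and tensor products, Invent. Math.
146 (2001) 399.
\bibitem{N} A. Nakayashiki, The chiral space of local operators in
$SU(2)$-invariant Thirring model, Commun. Math. Phys. 245 (2004) 279.
\bibitem{Ne} N. Nekrasov, BPS/CFT correspondence: non-perturbative
Dyson-Schwinger equations and $qq$-characters, JHEP 03 (2016) 181.
\bibitem{Ri} C. M. Ringel, Exceptional modules are tree modules, Linear Algebra
Appl. 275/276 (1998) 471.
\bibitem{Sm} F. Smirnov, Form Factors in Completely Integrable Models of Quantum
Field Theory, World Scientific, 1992.
\bibitem{WP} S. O. Warnaar and P. Pearce, Exceptional structure of the dilute
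$A_3$ model: $E_8$ and $E_7$ Rogers-Ramanujan identities, J. Phys. A27 (1994)
L891.
\bibitem{Z} A. B. Zamolodchikov, Integrals of motion and S-matrix of the
(scaled) $T=T_c$ Ising model with magnetic field, Int. J. Mod. Phys. A4 (1989)
4235.
\end{thebibliography}

\end{document}
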